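\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Def}{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Ass}{Assumption}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\newtheorem{Cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\pd}{\partial}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lr}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Instability of bound states of nonlinear Schr\"odinger equations without the Fermi golden rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

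\begin{document}
\maketitle

\begin{abstract}
We study nondegenerate radial bound states of nonlinear Schr\"odinger equations with a radial potential in $\R^3$. The nonlinearity is any finite sum of powers between the mass critical and the energy critical one, other than the pure cubic. We prove that the sufficient condition for stability of Grillakis, Shatah and Strauss is also necessary, whatever the Morse index. In particular, sign-changing bound states are orbitally unstable, even when they are spectrally stable. We assume neither smallness nor any form of the Fermi golden rule. For an explicit countable set of exponents we need a nonresonance condition.
\end{abstract}

\section{Introduction}

This paper concerns the bound states $e^{i\om t}\Phi_\om(x)$ of the equation
\begin{equation}\label{eq:nls}
iu_t=-\Delta u+V(|x|)u+\sum_{q\in\cP}a_q|u|^{q-1}u,\qquad x\in\R^3,
\end{equation}
where $\cP$ is a finite subset of $(7/3,5)$. A bound state is a critical point of the energy $E$ on a level set of the charge $Q$. Let $\iota$ be its Morse index on this level set, and let $d(\om)=E(\Phi_\om)+\om Q(\Phi_\om)$. When $d''(\om)\ne0$, Grillakis, Shatah and Strauss \cite{GSS1,GSS2} proved stability if $\iota=0$, and found an exponentially growing mode if $\iota$ is odd.

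It is natural to ask whether the minimality of the energy is necessary for stability. Two cases escape this theory. The first is $d''(\om)=0$. When the linearized Hamiltonian has one negative eigenvalue, it was treated by Comech and Pelinovsky \cite{CP03}, Ohta \cite{O11} and Maeda \cite{M12}. The second is the case in which $\iota$ is positive and even, and it is our subject.

Some bound states with even $\iota$ are covered by the instability criteria of \cite{G88,J88,M10}. Others have no growing mode at all, for instance certain small excited states \cite{TY02}. The Hamiltonian structure alone cannot decide their stability, since the excited states of a linear Schr\"odinger equation are stable. Nevertheless, Cuccagna \cite{C09} formulated a conjecture according to which real sign-changing bound states are orbitally unstable. The expected reason is that an oscillation of negative energy grows when it emits radiation. The coupling with radiation is usually measured by a coefficient of a normal form, and its nonvanishing is called the nonlinear Fermi golden rule \cite{S93,SW04}. The instability theorems for spectrally stable states in \cite{C09,CM15,CM16} take this rule as a hypothesis. It has been verified only in special situations; see the survey \cite{CM21}.

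We prove the instability without this hypothesis, for radial bound states of any size and for every nonlinearity in (\ref{eq:nls}) except the pure cubic. We assume that the bound state is nondegenerate at frequency zero and at the edge of the continuous spectrum. The internal modes may be arbitrary in number, embedded or of high multiplicity. They may also be resonant with each other, unless the relevant exponent belongs to an explicit set of rational numbers.

The proof uses no normal form. It rests on two observations.
\begin{enumerate}
\item[(A)] If the imaginary part of a linear oscillation vanishes on the nodal set of $\Phi_\om$, the oscillation has positive energy. So during an oscillation of nonpositive energy, the curve $|x|\mapsto u(t,x)\in\C$ sweeps across the origin near some nodal sphere. Such an event is called a phase slip.
\item[(B)] The function $|z|^{q-1}z$ is not smooth at $z=0$ if $q\ne3$. Hence a phase slip emits waves of arbitrarily high frequency, and their amplitude can be computed.
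\end{enumerate}
The main difficulty is that the solution can also have zeros far out in its tail. We do not know their structure, and they can emit much stronger waves than the nodal spheres. To rule out a cancellation, we test the equation with a narrow beam through the phase slip. A counting argument for semialgebraic functions gives a speed at which the beam misses all the emissions from the tail.

Section \ref{sec:nr} states the assumptions and the results. Section \ref{sec:p} contains the linear estimates, the computation behind (B), the counting lemma and the construction of the beams. The theorems are proved in Section \ref{sec:pt}, and Section \ref{sec:e} gives examples.

\section{Notation and main results}\label{sec:nr}

\begin{Ass}[The equation]\label{ass:eq}
$V$ is a smooth, even, real function on $\R$, and $|V^{(l)}(r)|\le C_le^{-\kappa|r|}$ for some $\kappa>0$ and all $l\geq0$. The set $\cP\subset(7/3,5)$ is finite and contains an element other than $3$. The coefficients $a_q$ are real and nonzero.
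\end{Ass}

The case $V=0$ is allowed. We put
\[
p:=\min(\cP\setminus\{3\}),\qquad F_q(z):=|z|^{q-1}z .
\]
Fix $\om>0$. For radial $u$, the function $v=e^{-i\om t}ru$ of $t$ and $r=|x|$ solves
\begin{equation}\label{eq:v}
iv_t=-v''+\om v+N(v),\qquad N(v):=Vv+\sum_{q}a_qr^{1-q}F_q(v).
\end{equation}
The radial energy space becomes $X=H^1_0((0,\infty),\C)$. We write $\lr{v}{w}=\mathrm{Re}\int_0^\infty v\bar w\,dr$. The Cauchy problem is locally well posed in $X$, and it conserves
\[
E(v)=\int_0^\infty\Big(\frac{|v'|^2+V|v|^2}{2}+\sum_q\frac{a_qr^{1-q}|v|^{q+1}}{q+1}\Big)dr,\qquad Q(v)=\frac12\int_0^\infty|v|^2dr ;
\]
see \cite{Caz}. Let $S=E+\om Q$.

\begin{Def}
A bound state is a nonzero $\phi\in X$ with $S'(\phi)=0$. Let
\[
\mathcal{U}_\ep=\{v\in X\mid \inf_{\theta\in\R}\|v-e^{i\theta}\phi\|_X<\ep\}.
\]
We call $\phi$ stable if for each $\ep>0$ there is $\ep'>0$ such that the solutions of $(\ref{eq:v})$ starting in $\mathcal{U}_{\ep'}$ remain in $\mathcal{U}_\ep$ for all $t\ge0$. Otherwise we call it unstable.
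\end{Def}

By the ordinary differential equation, a bound state is real up to a constant phase, and we take it real. It satisfies $\phi'(0)\neq0$ and $|\phi(r)|\asymp e^{-\sqrt\om r}$ for large $r$. Its positive zeros $r_1<\dots<r_J$, $J\geq0$, are simple. We call them the nodes. The linearized Hamiltonian is
\[
L:=S''(\phi)=-\pd_r^2+\om+\cV,\qquad \cV w=V_1w+V_2\bar w,
\]
where $V_1=V+\sum_q\frac{q+1}{2}a_q|\phi/r|^{q-1}$ and $V_2=\sum_q\frac{q-1}2a_q|\phi/r|^{q-1}$. It acts on real and imaginary parts as $L_\pm=-\pd_r^2+\om+V_1\pm V_2$, and $\ker L_-=\R\phi$. For $\tau>0$, the function $\xi_1e^{-i\tau t}+\bar\xi_2e^{i\tau t}$ solves $iw_t=Lw$ if and only if
\begin{equation}\label{eq:eig}
\begin{aligned}
-\xi_1''+(\om+V_1)\xi_1+V_2\xi_2&=\tau\xi_1,\\
-\xi_2''+(\om+V_1)\xi_2+V_2\xi_1&=-\tau\xi_2,
\end{aligned}
\qquad \xi_1(0)=\xi_2(0)=0.
\end{equation}
Let $\cE$ be the set of $\tau>0$ for which (\ref{eq:eig}) has a nonzero solution in $L^2$.

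If $\ker L_+=\{0\}$, then $\phi$ lies on a $C^1$ curve of bound states $\phi_\om$. The function $d(\om)=E(\phi_\om)+\om Q(\phi_\om)$ then satisfies $d''(\om)=-\lr{L_+^{-1}\phi}{\phi}$.

\begin{Ass}[Nondegeneracy]\label{ass:nd}
\ \begin{enumerate}
\item[$(\mathrm{i})$] $\ker L_+=\{0\}$ and $d''(\om)\ne0$.
\item[$(\mathrm{ii})$] For $\tau=\om$, the system $(\ref{eq:eig})$ has no nonzero bounded solution.
\end{enumerate}
\end{Ass}

\begin{Ass}[Exceptional exponents]\label{ass:p}
If $p\neq4$ and $p$ is a rational number whose numerator in lowest terms is even, then the elements of $\cE$ are linearly independent over $\mathbb{Q}$.
\end{Ass}

\begin{Rem}
Assumption $\ref{ass:p}$ is empty if $p$ is irrational, or for instance if $p=5/2$, $7/2$, $11/3$, $4$ or $9/2$.
\end{Rem}

Let $n(L)$ be the number of negative eigenvalues of $L$. Put $\iota=n(L)-1$ if $d''(\om)>0$, and $\iota=n(L)$ if $d''(\om)<0$. We recall the following from \cite{GSS1,GSS2}.

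\begin{Thm}[Grillakis, Shatah and Strauss]\label{thm:gss}
Under Assumptions $\ref{ass:eq}$ and $\ref{ass:nd}\,(\mathrm{i})$, the form $\lr{Lw}{w}$ is nondegenerate on $\{\phi,i\phi\}^\perp$ and has Morse index $\iota$ there. If $\iota=0$, then $\phi$ is a local minimizer of $E$ on $\{Q=Q(\phi)\}$ and is stable.
\end{Thm}

Our results are the following.

\begin{Thm}\label{thm:escape}
Under Assumptions $\ref{ass:eq}$, $\ref{ass:nd}$ and $\ref{ass:p}$, there is $\ep_0>0$ such that no solution of $(\ref{eq:v})$ with
\[
Q(v)\le Q(\phi),\qquad E(v)<E(\phi)
\]
remains in $\mathcal{U}_{\ep_0}$ for all $t\ge0$.
\end{Thm}

\begin{Thm}\label{thm:criterion}
Under Assumptions $\ref{ass:eq}$, $\ref{ass:nd}$ and $\ref{ass:p}$, the following are equivalent.
\begin{enumerate}
\item[$(\mathrm{i})$] $\phi$ is stable.
\item[$(\mathrm{ii})$] $\phi$ is a local minimizer of $E$ on $\{v\in X\mid Q(v)=Q(\phi)\}$.
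\item[$(\mathrm{iii})$] $\iota=0$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor:nodal}
Under the same assumptions, if $\phi$ changes sign, then the solution $e^{i\om t}\phi(|x|)/|x|$ of $(\ref{eq:nls})$ is orbitally unstable in $H^1(\R^3)$. For $V=0$ this remains true when translations are included in the orbit.
\end{Cor}

\begin{Rem}
The method gives nothing for the pure cubic equation. We do not treat nonradial bound states, or the case $d''(\om)=0$.
\end{Rem}

\section{Preliminaries}\label{sec:p}

Assumptions \ref{ass:eq} and \ref{ass:nd} are in force from now on. The letters $\kappa$ and $c$ denote small positive constants that may decrease from line to line, and $\jb{t}=1+|t|$.

Fix a small $\nu>0$, depending on $\cP$, and set
\[
m(r)=\max(r^{1/2-\nu},r^{1/2+\nu}),\qquad \|w\|_Y=\sup_{r>0}\frac{|w(r)|}{m(r)},\qquad \|G\|_Z=\int_0^\infty m|G|\,dr .
\]
Since $|w(r)|\lesssim\min(r^{1/2},1)\|w\|_X$, we have $\|w\|_Y\lesssim\|w\|_X$. For $q\in\cP$, $\alpha\in\{q-1,2,3\}$ and $R\geq1$,
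\begin{equation}\label{eq:holder}
\int_0^\infty m^2\Big|\frac wr\Big|^\alpha dr\lesssim\|w\|_X^\alpha,\qquad
\int_R^\infty m^{2+\nu}r^{1-q}|w|^{q-1-\nu}dr\lesssim\|w\|_{H^1(R,\infty)}^{q-1-\nu}.
\end{equation}
Near $r=0$ this follows from the pointwise bound and $q<5$. Near infinity it follows from H\"older's inequality and $q>7/3$. We take $\nu$ so small that (\ref{eq:holder}) also holds with $2\nu$ in place of $\nu$. The derivative of $N$ satisfies
\[
|DN(\phi+w)-\cV|\lesssim\sum_q\big(|\phi/r|^{q-2}|w/r|+|w/r|^{q-1}\big).
\]
Hence $N$ maps bounded sets of $X$ to bounded sets of $Z$, and with $\rho=\|w\|_X+\|\tilde w\|_X$,
\begin{equation}\label{eq:lip}
\|N(\phi+w)-N(\phi+\tilde w)-\cV(w-\tilde w)\|_Z\lesssim(\rho+\rho^4)\|w-\tilde w\|_Y .
\end{equation}

Let $U(t)=e^{it(\pd_r^2-\om)}$ with the Dirichlet condition, and let
\[
D_\pm G(t)=-i\int_{\mp\infty}^tU(t-s)G(s)\,ds .
\]
A function $\chi(\tau)$ also denotes the Fourier multiplier in time which multiplies $e^{-i\tau t}$ by $\chi(\tau)$. The spectrum of a function is the support of its Fourier transform in time. Fix a real even $\chi_0\in C_c^\infty(-2,2)$ with $\chi_0=1$ on $[-1,1]$, and let $P_\La$ be the multiplier $\chi_0(\tau/\La)$.

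\begin{Lem}\label{lem:D}
The operators $D_\pm$ are bounded from $L^\infty(\R,Z)$ to $L^\infty(\R,Y)$. The norm of $(1-P_\La)D_\pm$ tends to $0$ as $\La\to\infty$.
\end{Lem}

\begin{proof}
The kernel $U(t;r,r')$ is a constant multiple of $t^{-1/2}e^{-i\om t}e^{i(r^2+r'^2)/4t}\sin(rr'/2t)$. From $|\sin z|\le|z|^{1/2\pm\nu}$ we get
\[
\|U(t)\|_{Z\to Y}\lesssim\min(|t|^{-1+\nu},|t|^{-1-\nu}).
\]
From $|\sin z|\le|z|^{1/2}$, the quotient $U(t;r,r')/(m(r)m(r'))$ tends to $0$ as $r+r'\to\infty$, locally uniformly in $t\neq0$. So $U(t)$ is norm continuous for $t\ne0$. Thus $D_\pm$ is convolution with a Bochner integrable kernel, and $P_\La$ is an approximate identity on such kernels.
\end{proof}

On functions $e^{-i\tau t}G(r)$, the operator $-D_\pm$ acts by the kernel
\begin{equation}\label{eq:green}
\begin{cases}
(e^{-\mu|r-r'|}-e^{-\mu(r+r')})/2\mu, & \tau=\om-\mu^2,\ \mu>0,\\
\min(r,r'), & \tau=\om,\\
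e^{\pm ikr}k^{-1}\sin kr'+1_{r'>r}\,k^{-1}\sin k(r-r'), & \tau=\om+k^2,\ k>0 .
\end{cases}
\end{equation}
For a real function $\theta(t)$ we write $\cV_\theta y=e^{i\theta}\cV(e^{-i\theta}y)$.

\begin{Lem}\label{lem:apriori}
Let $\tau_0\in(0,\infty)\setminus\cE$; this includes $\tau_0=\om$. There is $\eta>0$ with the following property. If $y\in L^\infty Y$ has spectrum in $\{||\tau|-\tau_0|\le\eta\}$, if $|\theta'|\le\eta$, and if $y=D_\pm(\cV_\theta y+G)$ for both signs, then
\[
\|y\|_{L^\infty Y}\le\eta^{-1}\|G\|_{L^\infty Z}.
\]
Moreover, every bounded subset of $\cE$ is finite.
\end{Lem}

\begin{proof}
Suppose that the estimate fails. Then there are $\eta_n\to0$ and $y_n,\theta_n,G_n$ with $\|y_n\|_{L^\infty Y}=1$ and $G_n\to0$. After a time translation and a change of phase, $\|y_n(0)\|_Y\ge1/2$ and $\theta_n(0)=0$. Let $y$ be a weak$^*$ limit. The functions
\[
(s,r')\mapsto U(-s;r,r')V_i(r')m(r')/m(r),\qquad r>0,
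\]
form a precompact family in $L^1(ds\,dr')$, by dominated convergence. Hence $y_n(0)$ converges in $Y$ to $D_\pm\cV y(0)$, and $y\ne0$. The limit solves $y=D_\pm\cV y$ and has spectrum in $\{\pm\tau_0\}$. So $y=\xi_1e^{-i\tau_0t}+\bar\xi_2e^{i\tau_0t}$, where $\xi$ solves (\ref{eq:eig}). By (\ref{eq:green}), $\xi$ is bounded, which excludes $\tau_0=\om$. If $\tau_0<\om$, then $\xi$ decays exponentially. If $\tau_0>\om$, then $\xi_2$ decays exponentially and $\xi_1=he^{\pm ikr}+O(e^{-\kappa r})$ for both signs, so $h=0$. In both cases $\tau_0\in\cE$, a contradiction.

The eigenvalues of (\ref{eq:eig}) in $(-\om,\om)$ lie outside the essential spectrum and are isolated. The estimate with $G=0$ shows that $\cE$ does not accumulate at $\om$. For $\tau>\om$, Levinson's theorem \cite[Chapter 3]{CL} shows that an $L^2$ solution is a multiple of the solution asymptotic to $(0,e^{-\sqrt{\om+\tau}\,r})$. By its Volterra equation, the value of this solution at $r=0$ is analytic in $\tau$ and tends to $(0,1)$ as $\tau\to\infty$. So its zeros are isolated.
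\end{proof}

The next lemma computes the source created at a node. Put
\[
g_q(b)=|b|^qb\quad(q\ne4),\qquad g_4(b)=b^5\log|b| .
\]

\begin{Lem}\label{lem:node}
Let $q\in\cP\setminus\{3\}$. For small $\de>0$, $y\in\R\setminus\{0\}$ and $w\in\C$ with $|w|\lesssim\de$, we can write $F_q(y+w)=T(y,w)+\varrho(y,w)$ with the following properties. The function $T$ is a polynomial in $w,\bar w$, and its coefficients are $O(|\log\de|)$ in $L^1_{\rm loc}(dy)$. Next,
\[
|\varrho|+\de|\nabla_w\varrho|\lesssim\de^qK(y/\de),\qquad K\in L^1(\R),\quad K(y)=O(|y|^{-1-c})\ \text{as}\ |y|\to\infty .
\]
Finally, there are a real number $\gamma_q\neq0$ and a polynomial $T_0$, independent of $\de$, such that
\[
\int_\R\varrho(y,w)\,dy=i\gamma_q\de^{q+1}g_q(\mathrm{Im}\,w/\de)+T_0(w,\bar w).
\]
\end{Lem}

\begin{proof}
Write $w=\alpha+i\beta$. First let $q\ne4$, so that $q$ is not an integer. Let $T$ be the Taylor polynomial in $w$ of degree $n=\lceil q\rceil$. Its coefficients are homogeneous in $y$ of degrees $q-l>-1$. The bound holds with $K=\min(|y|^{q-n},|y|^{q-n-1})$. The integral of $T$ over $(-R,R)$ is a combination of positive powers of $R$. Hence $\int\varrho\,dy$ is the constant term in the expansion of $\int_{-R}^RF_q(y+w)\,dy$ as $R\to\infty$. The shift by $\alpha$ produces only noninteger powers of $R$, so we may take $\alpha=0$. The constant term is then $i\gamma_q|\beta|^q\beta$, where
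\[
\gamma_q=\mathrm{f.p.}\int_\R(1+y^2)^{(q-1)/2}dy=\frac{\sqrt\pi\,\Gamma(-q/2)}{\Gamma((1-q)/2)}\neq0 .
\]

For $q=4$, the Taylor term of degree $5$ is $\frac38i\beta^5/|y|$. Let $T$ be the Taylor polynomial of degree $4$ plus $1_{|y|\ge\de}$ times this term. The bound holds with $K=\jb{y}^{-2}$. By direct integration, $\int_{-R}^RF_4(y+w)\,dy$ is a polynomial in $R,\alpha,\beta$ plus $\frac34i\beta^5\log(R/|\beta|)+o(1)$. This gives the formula with $\gamma_4=-3/4$.
\end{proof}

The following lemma will control the zeros in the tail. It makes no transversality assumption, and the set $\Sigma$ does not depend on the time scale $T$. Its proof is in the spirit of Yomdin's parametrization of semialgebraic sets \cite{Y87}.

\begin{Lem}\label{lem:poly}
Let $q\in\cP$ and $D,n\in\mathbb{N}$. There is $C$ such that for each complex polynomial $P(t,y)$ of degree at most $D$ there is a set $\Sigma\subset\R$, $\#\Sigma\le C$, with the following property. If $T>0$, $\mathrm{dist}(t_1,\Sigma)\ge CT$, $A\in C^n_c((-1,1)^2)$, and $\mu,\beta\in\R$ with $|\mu|\ge1$ and $|\beta|\le1$, then
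\[
\Big|\iint F_q(P(t_1+Ts,y))A(s,y)e^{i\mu(s+\beta y)}ds\,dy\Big|\le C|\mu|^{-n}\|A\|_{C^n}\sup_{|s|,|y|\le1}|P(t_1+Ts,y)|^q .
\]
\end{Lem}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $q$, $D$ and $n$. We use the basic properties of semialgebraic functions \cite[Chapter 2]{BCR}.

Let $g(t)$ be a real semialgebraic function of bounded complexity. We claim that there is a set $\Sigma$ of bounded cardinality such that
\begin{equation}\label{eq:tame}
|g^{(l)}(t)|\le C_l|g(t)|\,\mathrm{dist}(t,\Sigma)^{-l},\qquad t\notin\Sigma .
\end{equation}
Indeed, $g$ satisfies a nontrivial square-free equation $\sum_jb_j(t)g^j=0$ of bounded degree. Let $\Sigma$ consist of the discontinuities of $g$ and of the real parts of the complex zeros of the discriminant and of the nonzero $b_j$. Then $g$ extends holomorphically to the disc with center $t$ and radius $\frac12\mathrm{dist}(t,\Sigma)$. On this disc each $|b_j|$ is constant up to a bounded factor. Where $g\ne0$, the two largest terms of the equation are comparable. So $\log|g|$ takes its values in a bounded number of intervals of bounded length. By connectedness, either $g\equiv0$ on the disc or $|g|$ is constant there up to a bounded factor. Cauchy's estimates give (\ref{eq:tame}).

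We may assume $P\not\equiv0$. Write $P=a(t)\prod_j(y-\zeta_j(t))$ away from the zeros of the leading coefficient $a$, with the roots in lexicographic order. Let $-1=\alpha_0\le\alpha_1\le\dots\le1$ be the points $\pm1$ together with the points of $[-1,1]$ nearest to the $\mathrm{Re}\,\zeta_j$. Choose $\Sigma$, containing the zeros of $a$, so that (\ref{eq:tame}) holds for all the functions
\[
\mathrm{Re}\,a,\quad\mathrm{Im}\,a,\quad\alpha_i,\quad\alpha_{i+1}-\alpha_i,\quad\alpha_i-\mathrm{Re}\,\zeta_j,\quad\mathrm{Im}\,\zeta_j .
\]
On a nonempty strip $\alpha_i<y<\alpha_{i+1}$, substitute $y=(1-x)\alpha_i(t)+x\alpha_{i+1}(t)$ with $0<x<1$. Then $y-\mathrm{Re}\,\zeta_j$ is a convex combination of two functions of the same sign. So for fixed $x$, the function $y-\zeta_j$ does not vanish and satisfies (\ref{eq:tame}), uniformly in $x$. The same then holds for $P$ and for $F_q(P)$. If $C$ is large, the $s$-derivatives of $y$ and of the Jacobian are bounded, and $\pd_s(s+\beta y)\ge1/2$. It remains to integrate by parts $n$ times in $s$.
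\end{proof}

Finally, we construct approximate solutions of (\ref{eq:eig}) at high frequency. The potentials $V_1,V_2$ are not smooth at the nodes, so we must keep track of reflected waves.

\begin{Lem}\label{lem:wkb}
For each $M\in\mathbb{N}$ there is a finite set $\mathcal{D}\subset\R$ with the following property. Let $\si>0$ be small and $k\in[\si^{-3},\si^{-4}]$. For $|\la-k|\le\si^{-1}$ there is $e(r,\la)=(e_1,e_2)$, odd in $r$, which solves $(\ref{eq:eig})$ with $\tau=\om+\la^2$ up to an error whose $\la$-derivatives of each order $l\geq0$ are $O(\si^Me^{-\kappa r})$. It satisfies
\[
e=(\sin\la r,0)+O(\si),\qquad \pd_re=O(k).
\]
For bounded $r$, all $\la$-derivatives of $e$ and of $k^{-1}\pd_re$ are bounded. For $r\ge r_J+1$,
\begin{equation}\label{eq:waves}
e=\sum_{\pm}\sum_{h\in\mathcal{D}}e^{i\la(\pm r+h)}a_{\pm,h}(r,\la),\qquad|\pd_r^j\pd_\la^la_{\pm,h}|\lesssim\si^{l-j}.
\end{equation}
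The amplitudes and their $\la$-derivatives converge exponentially as $r\to\infty$, and the second components converge to $0$.
\end{Lem}

\begin{proof}
Extend $V_1,V_2$ evenly to $\R$. By the equation for $\phi$, they are smooth away from the points $\pm r_j$, and their $l$th derivatives are $O(|r\mp r_j|^{-l})$ near these points and $O(e^{-\kappa|r|})$ elsewhere.

Call $e^{i\la(\pm r+h)}a$ a wave if $a$ satisfies the bounds in (\ref{eq:waves}) on $\R$. Call it a decaying wave if the bounds hold with an extra factor $e^{-\kappa|r|}$. Call $e^{i\la h}a$ a local term if $a$ is supported within $O(\si)$ of one of the points $\pm r_j$ and $|\pd_\la^la|\lesssim\si^l$. Cutting off at scale $\si$ near these points, we see that $V_i$ times a wave or a local term is a sum of decaying waves and local terms.

Let $G$ be a decaying wave or a local term, and let $\mu^2=\la^2+2\om$. We claim that each of the equations
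\[
-z''-\la^2z=G,\qquad -z''+\mu^2z=G
\]
has an approximate solution which is $\si$ times a sum of waves and local terms, with an error which is $\si$ times a sum of decaying waves and local terms. If $G=e^{i\la(\pm r+h)}a$, take
\[
z=\mp\frac{e^{i\la(\pm r+h)}}{2i\la}\int_0^ra\,dr'\qquad\text{and}\qquad z=\frac{G}{\mu^2+\la^2},
\]
respectively. The errors are decaying waves of size $(k\si)^{-1}\le\si^2$. If $G$ is a local term, convolve it with $ie^{i\la|r|}/2\la$ or with $e^{-\mu|r|}/2\mu$. In the first case, a partition of unity at scale $\si$ splits the result into two waves and a local term. In the second case we cut off at distance $\si$ from the support of $G$, and the error is an exponentially small local term.

Start from $(e^{i\la r},0)$, apply the claim $M$ times to correct the error, take the odd part and divide by $i$. The shifts $h$ that occur belong to a finite set which depends only on $M$ and the nodes. The stated properties follow from the formulas.
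\end{proof}

\section{Proof of Theorems \ref{thm:escape} and \ref{thm:criterion}}\label{sec:pt}

We now add Assumption \ref{ass:p}, and we suppose that Theorem \ref{thm:escape} is false. We first pass to solutions that emit no radiation. Limit trajectories and two-sided Duhamel formulas of this kind are familiar from \cite{KK07,T04}.

\begin{Lem}\label{lem:trapped}
There is a sequence of weakly continuous solutions $v\in L^\infty(\R,X)$ of $(\ref{eq:v})$ such that
\begin{equation}\label{eq:nonrad}
v=D_+N(v)=D_-N(v),\qquad Q(v(t))\le Q(\phi),\qquad E(v(t))<E(\phi),
\end{equation}
and $v=e^{i\theta(t)}(\phi+w(t))$, where $\lr{w}{i\phi}=0$ and
\[
0<\de:=\sup_t\|w(t)\|_X\to0,\qquad|\theta'|\lesssim\de,\qquad\theta(0)=0,\qquad\|w(0)\|_X\ge\de/2 .
\]
\end{Lem}

\begin{proof}
For each $\ep>0$ there is a solution $\tilde v$ that stays in $\mathcal{U}_\ep$ for $t\geq0$, with $Q(\tilde v)\le Q(\phi)$ and $E(\tilde v)<E(\phi)$. Since $\|U(t)\|_{Z\to Y}$ is integrable, $U(-t)\tilde v(t)$ has a weak limit $v_+$ as $t\to\infty$, and
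\[
\tilde v(t)=U(t)\tilde v(0)-i\int_0^tU(t-s)N(\tilde v)\,ds=U(t)v_++i\int_t^\infty U(t-s)N(\tilde v)\,ds .
\]
By the Arzel\`a--Ascoli theorem there are $t_n\to\infty$ such that $\tilde v(t_n+t)\rightharpoonup v(t)$ in $X$ for every $t$. By (\ref{eq:holder}) with $2\nu$, we have $N(\tilde v(t_n+t))\to N(v(t))$ in $Z$. Free waves tend weakly to zero, so $v=D_\pm N(v)$. The functionals $Q$ and $E$ are weakly lower semicontinuous on $X$, and so is the distance to the orbit of $\phi$. This gives (\ref{eq:nonrad}).

Let $\theta(t)$ be a continuous argument of $\int v(t)\phi\,dr$. Then $\lr{w}{i\phi}=0$ and $\de\lesssim\ep$. We have $\de>0$ because $E(v(t))<E(\phi)$. Also $|\theta'|\lesssim\|S'(v)\|_{X^*}\lesssim\de$. The last two conditions hold after a time translation and a change of phase.
\end{proof}

We omit the index of the sequence and pass to subsequences freely. All constants are independent of $\de$. For $t_0\in\R$ write
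\begin{equation}\label{eq:frame}
v(t)=e^{i\theta(t_0)}(\phi+w_{t_0}(t)),\qquad\|w_{t_0}(t)\|_X\lesssim\de\jb{t-t_0}.
\end{equation}
Let $\chi$ be a real even multiplier with $\chi(0)=0$, such that $\chi$ or $1-\chi$ is in $C_c^\infty$. Its kernel is real and rapidly decreasing. Evaluating $\chi N(v)$ at each time $t_0$ by (\ref{eq:frame}) and (\ref{eq:lip}), we obtain
\begin{equation}\label{eq:filter}
\chi v=D_\pm(\cV_\theta\chi v+G),\qquad\|G\|_{L^\infty Z}\lesssim\de^2 .
\end{equation}
It follows that
\begin{equation}\label{eq:quad}
\|\chi v\|_{L^\infty Y}\lesssim\de^2
\end{equation}
in two cases. The first is when $\chi$ is supported near $\pm\tau_0$, where $\tau_0\in(0,\infty)\setminus\cE$, by Lemma \ref{lem:apriori}. The second is $\chi=1-P_\La$ with $\La\ge\La_0$ large. There we apply $1-P_{\La/2}$ to (\ref{eq:filter}) and absorb the linear term by Lemma \ref{lem:D}.

\begin{Lem}\label{lem:decay}
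We have $|w(t,r)|\lesssim m(r)(\de e^{-\kappa r}+\de^2)$.
\end{Lem}

\begin{proof}
We may assume $r\ge1$. The function $z=v-e^{i\theta}\phi=e^{i\theta}w$ satisfies $z=D_\pm(G_1+G_2)$, where
\[
G_1=e^{i\theta}(\theta'\phi+\cV w)=O(\de e^{-\kappa r}),\qquad\|G_2\|_{L^\infty Z}\lesssim\de^2 .
\]
Write $1=\chi_1+\chi_2+\chi_3$. Here $\chi_1$ is the sum of $1-P_{\La_0}$ and a narrow even cutoff equal to $1$ near $\pm\om$, while $\chi_2\in C_c^\infty(-\infty,\om)$ and $\chi_3\in C_c^\infty(\om,\infty)$. The term $\chi_1z$ satisfies the bound by (\ref{eq:quad}) and $\chi_1e^{i\theta}=O(\de)$. The contributions of $G_2$ to the other two terms are $O(\de^2m)$.

By (\ref{eq:green}), the kernel of $\chi_2D_+$ has $L^1_t$ norm $O(e^{-\kappa|r-r'|})$. Hence $\chi_2D_+G_1=O(\de e^{-\kappa r})$. The last line of (\ref{eq:green}) gives
\[
\chi_3D_\pm G_1=H(t,\pm r)+H_0(t,r).
\]
The kernel that produces $H_0$ is supported in $r'>r$ and has $L^1_t$ norm $O(\jb{r-r'})$, so $H_0=O(\de e^{-\kappa r})$. The function $H(t,\cdot)$ is polynomially bounded on $\R$, and its Fourier transform in $r$ is supported in a fixed compact subset of $(0,\infty)$. It can therefore be recovered, by convolution with a fixed Schwartz function, from the odd function
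\[
H(t,r)-H(t,-r)=-\chi_3(D_+-D_-)G_2=O(\de^2m(r))\qquad(r>0).
\]
Thus $H=O(\de^2m)$ for $r\ge1$.
\end{proof}

\begin{Lem}\label{lem:high}
There are $\La$ and $c>0$ such that $\|(1-P_\La)v\|_{L^\infty Y}\lesssim\de^{p+c}$.
\end{Lem}

\begin{proof}
Fix $t_0$ and write $z=w_{t_0}$. We suppress powers of $\jb{t-t_0}$, which are absorbed by the kernels of the multipliers. With this convention $z$ satisfies the bound of Lemma \ref{lem:decay}. Expanding each $F_q(\phi+z)$ to the degree $\lfloor q\rfloor$, we get
\[
N(\phi+z)=N(\phi)+\cV z+N_2(z)+N_3,\qquad|N_3|\lesssim\sum_{q\ne3}r^{1-q}|z|^q\min(1,|z/\phi|)^{c_0},
\]
where $N_2$ is a polynomial in $z,\bar z$ with terms of degrees $2$ to $4$, and $c_0>0$ is small.

Let $R=c_1\log(1/\de)$ with $c_1$ small. On $(0,R)$ we use $|z|\lesssim\de\min(r^{1/2},1)$, the simplicity of the zeros of $\phi$, and the lower bound for $|\phi|$ at infinity. They give $\int_0^Rm|N_3|\lesssim\de^{p+c_0/2}$. On $(R,\infty)$, Lemma \ref{lem:decay} gives $|z|\lesssim m\de^{1+c}$, and we use (\ref{eq:holder}). Hence $\|N_3\|_Z\lesssim\de^{p+c}$.

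Put $\mathcal{H}(\La)=\|(1-P_\La)v\|_{L^\infty Y}$. The multiplier $1-P_{9\La}$ annihilates $N_2(P_\La z)$. As in (\ref{eq:lip}), we have $\|N_2(z)-N_2(P_\La z)\|_Z\lesssim\de\mathcal{H}(\La)$. So for $\chi=1-P_{9\La}$, the term $G$ in (\ref{eq:filter}) is $O(\de\mathcal{H}(\La)+\de^{p+c})$. Absorbing the linear term as before,
\[
\mathcal{H}(9\La)\lesssim\de\mathcal{H}(\La)+\de^{p+c}\qquad(\La\geq\La_0).
\]
Since $\mathcal{H}(\La_0)\lesssim\de^2$ and $p<5$, three iterations finish the proof.
\end{proof}

We fix this $\La$ and set
\[
v_L=P_\La v=\phi+w_L,\qquad v_H=v-v_L,\qquad b_j^\de(t)=\de^{-1}\mathrm{Im}\,w_L(t,r_j).
\]
By (\ref{eq:frame}) with $t_0=0$, we have $\|\pd_t^lw_L(t)\|_X\lesssim_l\de\jb{t}$ for all $l$. The functions $b^\de_j$ are entire. The next lemma is observation (A) of the introduction.

\begin{Lem}\label{lem:slip}
There is a node $r_j$ such that $b_j^\de$ converges, locally uniformly on $\C$, to a nonzero trigonometric polynomial $b_j$ with frequencies in $\pm\cE$.
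\end{Lem}

\begin{proof}
By (\ref{eq:nonrad}), $S(v)-S(\phi)<-\om(Q(\phi)-Q(v))\le0$. Expanding $S$ and $Q$, we get
\[
\lr{Lw}{w}\le o(\de^2),\qquad\lr{w}{\phi}=O(\de^2)
\]
for all $t$. The functions $(v(t)-\phi)/\de$ converge weakly in $X$, for every $t$, to a solution $W$ of $iW_t=LW$. Since $v-\phi=w+i\theta\phi+O(\de^2\jb{t}^2)$, the limit $W$ is the sum of a bounded function and a real Lipschitz function of $t$ times $i\phi$. It satisfies $\lr{LW}{W}\le0$ and $\lr{W}{\phi}=0$. The inequality $\|w(0)\|_X\ge\de/2$ and the compactness of $\cV$ give $\lr{\cV W(0)}{W(0)}<0$. As $\lr{W(0)}{i\phi}=0$, we conclude that $W(0)\notin i\R\phi$.

By (\ref{eq:quad}) and Lemma \ref{lem:apriori}, the spectrum of $W$ is a finite subset of $\{0\}\cup\pm\cE$, and $P_\La W=W$. Therefore
\[
W=A_0+iB_0+i\gamma t\phi+A(t)+iB(t),
\]
where $A_0,B_0,\gamma$ are real and independent of $t$, and $A,B$ are real trigonometric polynomials in $t$ with frequencies in $\pm\cE$. The equation gives $L_-B_0=0$ and $L_+A_0=-\gamma\phi$. Thus $0=\lr{A_0}{\phi}=\gamma d''(\om)$. Hence $\gamma=0$, $A_0=0$ and $B_0\in\R\phi$. It follows that $(A,B)\ne0$, and that $b^\de_j\to b_j:=B(\cdot,r_j)$.

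We have $A_t=L_-B$ and $B_t=-L_+A$, so that
\[
\frac{d}{dt}\lr{A}{B}=2\lr{L_-B}{B}-\lr{LW}{W}\ge2\lr{L_-B}{B}.
\]
So the time average of $\lr{L_-B}{B}$ is nonpositive. Suppose that $B$ vanishes identically at all the nodes, or that there are no nodes. On each nodal interval, $\phi$ is the ground state of $L_-$ with Dirichlet conditions, with eigenvalue $0$. Hence $\lr{L_-B}{B}\ge0$, and equality must hold for all $t$. So $B(t)$ is a multiple of $\phi$ on each nodal interval. Since $B(t)$ is $C^1$ and the nodes are simple, $B(t)\in\R\phi$. Then $A_t=0$, which gives $A=0$ and in turn $B=0$. This is a contradiction.
\end{proof}

The convergence in Lemma \ref{lem:slip} comes with no rate, so we must select the time of the phase slip from $b_j^\de$ itself. Call an integer $n\ge0$ \emph{singular} if $g_p(t^n)$ is not smooth at $t=0$. For $p=4$ this means $n\ge1$. For $p\neq4$ it means that $np$ is not an even integer.

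Let $t_\de$ be a bounded sequence of times. Along a subsequence, each derivative $|\pd_t^nb_j^\de(t_\de)|$ is either $\de^{o(1)}$, or $O(\de^\alpha)$ for some $\alpha>0$. Let $n_j\in\{0,1,\dots,\infty\}$ be the least $n$ for which the first alternative holds.

\begin{Lem}\label{lem:time}
We can choose $t_\de$ so that some $n_j$ is finite and singular.
\end{Lem}

\begin{proof}
Take $j$ from Lemma \ref{lem:slip}, and write $b_j=\sum_l\beta_l\sin(\tau_lt+\alpha_l)$ with $\beta_l>0$ and distinct $\tau_l\in\cE$. If the $\tau_l$ are independent over $\mathbb{Q}$, then by Kronecker's theorem all the phases come close to $2\pi\mathbb{Z}$ simultaneously. So $b_j$ has a simple zero. We take for $t_\de$ the nearby zero of $b^\de_j$. Then $n_j=1$, which is singular.

Otherwise every odd integer is singular, by Assumption \ref{ass:p}. Since $b_j$ has mean zero, it has a real zero of odd order $n$. Let $z_1,\dots,z_n$ be the nearby complex zeros of $b_j^\de$. We may assume that each distance $|z_l-z_{l'}|$ is either $\de^{o(1)}$ or $O(\de^\alpha)$, for a fixed $\alpha>0$. The second alternative is an equivalence relation, and complex conjugation permutes its classes. As $n$ is odd, some class of odd size $n'$ is invariant under conjugation. It contains a real zero $t_\de$. On a fixed complex neighborhood of $t_\de$, we have $b_j^\de=(t-t_\de)^{n'}\tilde b+O(\de^\alpha)$, where $\tilde b$ is holomorphic and bounded, and $|\tilde b(t_\de)|=\de^{o(1)}$. Hence $n_j=n'$.
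\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:escape}]
We translate time so that $t_\de=0$. This does not affect the bounds on $w_L$ and $v_H$. Among the nodes with finite singular $n_j$, choose one with the least $n_j$, and denote it by $r_*$. Put $s_j=n_j(p+1)$, and let $s_*$ be the value of $s_j$ at $r_*$. By Taylor's formula, there is $\alpha>0$ such that for $|t|\le1$,
\begin{equation}\label{eq:b}
b_j^\de(t)=
\begin{cases}
t^{n_j}B_j(t)+O(\de^\alpha), & n_j<\infty,\\
O(\de^\alpha+|t|^{8s_*+10}), & n_j=\infty .
\end{cases}
\end{equation}
Here $B_j$ is real, its derivatives are bounded uniformly in $\de$, and $|B_j(0)|=\de^{o(1)}$.

Let $\si=\de^{\ep}$, where $\ep>0$ will be fixed in Step 5. The exponents $c$ below do not depend on $\ep$, although the implicit constants may. We call a quantity negligible if it is $O(\de^l)$ for every $l$. We apply Lemma \ref{lem:wkb} with $M\geq10/\ep$ and with a frequency $k\in[\si^{-3},\si^{-4}]$ that will be chosen in Step 3.

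\medskip\noindent
\emph{Step 1. The beam.} Take $\psi\in C_c^\infty(-1,1)$ with $\int\psi=1$. With $\la=k+\xi/\si$, define
\[
\Psi(t,r)=\int\psi(\xi)e^{-i\la r_*}e^{-i(\om+\la^2)t}e(r,\la)\,d\xi,\qquad
\cT(G)=\int_\R\int_0^\infty(\bar G\Psi_1+G\Psi_2)\,dr\,dt .
\]
Then $|\Psi|\lesssim\min(1,kr)$ and $|\pd_r\Psi|\lesssim k$. Each term of (\ref{eq:waves}) contributes to $\Psi$ the function
\begin{equation}\label{eq:beam}
e^{i(kx-k^2t)}\,e^{-i\om t}\int\psi(\xi)\,a_{\pm,h}(r,\la)\,e^{i\xi(x-2kt)/\si-i\xi^2t/\si^2}d\xi,\qquad x=\pm r+h-r_* .
\end{equation}
Integration by parts in $\xi$ shows that, for every $l$,
\begin{equation}\label{eq:off}
|\Psi|\lesssim_l\si^l\jb{t}^{-l}\min(r,1)\qquad\text{if}\ |t|\ge\si^2\ \text{and}\ r\le k|t| .
\end{equation}
For $|t|\geq1$ and $r\ge k|t|$, van der Corput's lemma gives $|\Psi|\lesssim|t|^{-1/2}$. Hence $\|\Psi(t)\|_Y\lesssim k\jb{t}^{-1-\nu}$, and
\begin{equation}\label{eq:Tbound}
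|\cT(G)|\lesssim k\|G\|_{L^\infty Z}.
\end{equation}

As $t\to\pm\infty$, $\Psi_2(t)$ tends to zero in $L^2$ and $\Psi_1(t)$ approaches a free wave in $L^2$. By (\ref{eq:nonrad}), $U(-t)v(t)$ tends weakly to zero in both time directions. So when we test (\ref{eq:v}) with $\Psi$, there are no boundary terms at $t=\pm\infty$. Since $e$ solves (\ref{eq:eig}) up to $O(\si^M)$, we obtain
\begin{equation}\label{eq:identity}
\cT(N(v)-\cV v)=O(\de^{10}).
\end{equation}

\medskip\noindent
\emph{Step 2. Localization.} Write $N=N_0+N_1$, where $N_1(v)=\sum_{q\ne3}a_qr^{1-q}F_q(v)$ and $N_0$ contains the linear and cubic terms. The functions $N_0(v_L)$ and $\cV v_L$ have spectrum in $[-6\La,6\La]$, so $\cT$ annihilates them. Thus (\ref{eq:identity}) says that $\cT(G)=O(\de^{10})$ for
\[
G=N(v)-N_0(v_L)-\cV v_H .
\]
Let $R_2=C_2\log(1/\de)$ with $C_2$ large. On $r\geq R_2$ we have $|v|\lesssim m\de^2$ by Lemma \ref{lem:decay}, and $v,v_L$ are $O(\de)$ in $H^1(R_2,\infty)$, uniformly in $t$. By the second estimate in (\ref{eq:holder}), $N_1(v)$ is $O(\de^{p+1+\nu})$ in $Z$ on this region. The remaining part of $G$ is bounded there by a constant times
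\[
\big(e^{-\kappa r}+r^{-2}(|v|^2+|v_L|^2)\big)|v_H|,
\]
which is $O(\de^{p+2})$ in $Z$ by Lemma \ref{lem:high}. On the other hand, (\ref{eq:lip}) and Lemma \ref{lem:high} give
\[
\|G(t)-N_1(v_L(t))\|_Z\lesssim\jb{t}^4\de^{p+1+c}.
\]
We use this for $r\le2R_2$, where (\ref{eq:off}) applies as soon as $|t|\geq\si^2$. Together with (\ref{eq:Tbound}), we get
\begin{equation}\label{eq:local}
\cT\big(\chi_0(t/\si)\chi_0(r/R_2)N_1(v_L)\big)=O(k\de^{p+1+c}).
\end{equation}

\medskip\noindent
\emph{Step 3. The tail and the choice of $k$.} Let $R_1\asymp\log(1/\de)$ be the largest radius at which $|\phi|=C_1\de$, with $C_1$ large. Cover $[R_1,2R_2]$ by $O(R_2/\ell)$ cells $|r-r_0|<\ell$, where $\ell=\si^{1/2}$, and take a smooth partition of unity at this scale.

On the cells we have $|v|\lesssim\de\jb{t}$. Hence for $|t|\leq1$,
\[
v_L''=(\om+V-i\pd_t)v_L+G_0,\qquad \pd_t^lv_L=O(\de),\qquad\pd_t^lG_0=O(\de^{7/3}).
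\]
Integrate this equation twice from $r_0$ and iterate it $n$ times. This expresses $v_L$ as a function with bounded derivatives of all orders, plus $O(\de^{7/3}+\ell^{2n})$. We then use Taylor's formula. We find that on each cell, for $|t|\le2\si$, the function $v_L$ differs by $O(\de^{7/3})$ from a polynomial $P(t,y)$ in $t$ and $y=(r-r_0)/\ell$. The degree of $P$ is bounded in terms of $\ep$, and $P$ does not depend on $k$. Replacing $v_L$ by $P$ on every cell changes (\ref{eq:local}) by $O(R_2\de^{p+4/3})$.

Fix a cell and a term (\ref{eq:beam}). Put
\[
t_1=\frac{\pm r_0+h-r_*}{2k},\qquad T=\frac{2\ell}k,\qquad t=t_1+Ts .
\]
The term is negligible unless $|t|\le\si^2$ and $|x-2kt|\le\ell/2$. So we may cut it off smoothly to $|s|<1$. Its phase $kx-k^2t$ equals $-2k\ell(s\mp y/2)$ up to a constant. Its amplitude has $C^n$ norm $O(\si^{-n/2})$ in $(s,y)$, whereas $k\ell\geq\si^{-5/2}$. We apply Lemma \ref{lem:poly} with $n\geq10/\ep$. It shows that the cells contribute $O(\de^{10})$ in total, provided that
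\begin{equation}\label{eq:avoid}
|\pm r_0+h-r_*-2kt|\ge C\ell
\end{equation}
for every cell, every time $t$ in the sets $\Sigma$ of that cell, both signs and all $h\in\mathcal{D}$.

Since $r_0\ge R_1\to\infty$, each condition (\ref{eq:avoid}) excludes from the values of $\log k$ an interval of length $O(\ell/R_1)$. There are $O(R_2/\ell)$ conditions. So the excluded set has measure $O(R_2/R_1)=O(1)$. But $\log k$ ranges over an interval of length $\ep\log(1/\de)\to\infty$. We can therefore fix $k$ such that (\ref{eq:avoid}) holds.

\medskip\noindent
\emph{Step 4. The interior.} Suppose that all time derivatives of a function $G$ are $O(\de^{-1})$ in $L^1(dr)$ for $|t|\le1$. Then $\cT(\chi_0(t/\si)G)$ is negligible, by integration by parts in $t$. We call such $G$ slow.

On $r\le C_1\de^2$ we use $|v_L|\lesssim\de r^{1/2}$ and $|\Psi|\lesssim kr$. This region contributes $O(k\de^6)$ to (\ref{eq:local}), and $6>p+1$. On $C_1\de^2\le r\le R_1+1$, outside small fixed neighborhoods of the nodes, we have $|w_L|\le|\phi|/2$ and $|\pd_t^lw_L|\lesssim_l|\phi|$ if $C_1$ is large. There $N_1(v_L)$ is slow.

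Near $r_j$ we take $y=\phi(r)$ as the variable of integration and apply Lemma \ref{lem:node}. The polynomial $T(\phi,w_L)$ is slow. In the integral of $\varrho$ we freeze $w_L$, $\Psi$, $r^{1-q}$ and the Jacobian at $r=r_j$. Since $|w_L(t,r)-w_L(t,r_j)|\lesssim\de|r-r_j|^{1/2}$, the error is at most
\[
Ck\de^q\int_\R K(y/\de)\min(1,|y|^{1/2})\,dy\lesssim k\de^{q+1+c}.
\]
The polynomial $T_0$ gives a negligible term, again by integration by parts in $t$. The exponents $q>p$ give $O(k\de^{p+1+c})$. Dividing (\ref{eq:local}) by $\de^{p+1}$, we arrive at
\begin{equation}\label{eq:sum}
\sum_{j=1}^J\frac{r_j^{1-p}}{|\phi'(r_j)|}\,I_j=O(\si^{-4}\de^c),\qquad
I_j:=\int\chi_0(t/\si)\,g_p(b_j^\de(t))\,(\Psi_1-\Psi_2)(t,r_j)\,dt .
\end{equation}

\medskip\noindent
\emph{Step 5. The contradiction.} We fix $\ep$ so small that $\de^\alpha$ and $\si^{-4}\de^c$ are at most $\si^{8s_*+10}$. By (\ref{eq:b}), up to errors $O(\si^{8s_*+10})$, we may drop the nodes with $n_j=\infty$ and replace $b_j^\de$ by $t^{n_j}B_j$ at the other nodes.

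Since $|B_j(0)|=\de^{o(1)}$, the function $B_j$ has no zeros in $|t|\le2\si$. For $p\ne4$ we have $g_p(t^{n_j}B_j)=g_p(t^{n_j})g_p(B_j)$. For $p=4$ we have $g_4(t^{n_j}B_j)=g_4(t^{n_j})B_j^5+t^{5n_j}g_4(B_j)$, and the last term is smooth. So the remaining integral is negligible if $n_j$ is not singular. If $n_j$ is singular, the Fourier transform of $g_p(t^{n_j})$ is a nonzero multiple of $\tau^{-s_j-1}$ for $\tau>0$. Consequently, for $|\la-k|\le\si^{-1}$,
\[
\int\chi_0(t/\si)g_p(t^{n_j}B_j)e^{-i(\om+\la^2)t}dt=C_j^\de\,k^{-2s_j-2}(1+O(\si)),\qquad|C_j^\de|\asymp|B_j(0)|^{p+1}=\de^{o(1)}.
\]
By Lemma \ref{lem:wkb}, $(e_1-e_2)(r_j,\la)=\sin\la r_j+O(\si)$. Moreover,
\[
\int\psi(\xi)e^{-i\la r_*}\sin\la r_j\,d\xi=
\begin{cases}
\frac1{2i}+O(\si), & r_j=r_*,\\
O(\si), & r_j\ne r_* .
\end{cases}
\]
Every node with singular $n_j$ has $s_j\ge s_*$. Hence the node $r_*$ dominates, and the sum in (\ref{eq:sum}) has modulus at least $\de^{o(1)}k^{-2s_*-2}\ge\de^{o(1)}\si^{8s_*+8}$. But by (\ref{eq:sum}) it is $O(\si^{8s_*+10})$. This is a contradiction for small $\de$.
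\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion} and Corollary \ref{cor:nodal}]
By Theorem \ref{thm:gss}, (ii) and (iii) are equivalent and imply (i). If (ii) fails, there are data arbitrarily close to $\phi$ with the same charge and smaller energy. By Theorem \ref{thm:escape} their solutions leave $\mathcal{U}_{\ep_0}$, so (i) fails.

If $\phi$ changes sign, it is not the ground state of $L_-$. So $\lr{L_-B}{B}<0$ for some real $B$ orthogonal to $\phi$. Then $iB\in\{\phi,i\phi\}^\perp$, hence $\iota>0$ and $\phi$ is unstable. Finally, let $\Phi=\phi(|x|)/|x|$. If a radial function is close to $e^{i\theta}\Phi(\cdot-x_0)$, it is also close to $e^{i\theta}\Phi(\cdot+x_0)$, and so $x_0$ is small. This gives the statement about translations.
\end{proof}

\section{Examples}\label{sec:e}

\subsection{Small excited states}

Let $H=-\pd_r^2+V$ on $(0,\infty)$ with the Dirichlet condition. Let $-\om_0<-\om_1<\dots<0$ be its eigenvalues, and $\psi_0,\psi_1,\dots$ its normalized eigenfunctions. Fix $j\ge1$. Suppose that $-2\om_j$ is not an eigenvalue, and that the problem $H\psi=0$, $\psi(0)=0$ has no nonzero bounded solution.

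Let $q=\min\cP$ and $\beta=a_q\int r^{1-q}|\psi_j|^{q+1}dr\neq0$. Bifurcation from a simple eigenvalue gives sign-changing bound states
\[
\phi=s\psi_j+O(s^q),\qquad\om=\om_j-\beta s^{q-1}(1+o(1)),\qquad s\to+0 .
\]
The only eigenvalue of $L_+$ near zero is $(q-1)\beta s^{q-1}(1+o(1))$, and its eigenfunction is close to $\psi_j$. This gives Assumption \ref{ass:nd} (i). At $s=0$ and $\tau=\om$, the system (\ref{eq:eig}) splits into $H\xi_1=0$ and $(H+2\om_j)\xi_2=0$. Assumption \ref{ass:nd} (ii) is an open condition, so it also holds for small $s$. Thus these excited states are orbitally unstable whenever $p$ is not one of the exceptional exponents of Assumption \ref{ass:p}.

Suppose in particular that $H$ has exactly two eigenvalues and that $\om_0<2\om_1$. For small $s$, perturbation theory shows that $\cE$ is a single point near $\om_0-\om_1$, and that the radial linearized equation has no exponentially growing solution; compare \cite{TY02,C09}. Then Assumption \ref{ass:p} holds for every $p$, and the excited state is unstable for every nonlinearity allowed by Assumption \ref{ass:eq}. The first harmonic of the internal mode that reaches the continuous spectrum has order about $\om_1/(\om_0-\om_1)$. This number can be arbitrarily large, and it plays no role in the proof.

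\subsection{The double power equations}

Consider
\[
iu_t=-\Delta u+V(|x|)u+a_1|u|^{p_1-1}u+a_2|u|^{p_2-1}u,\qquad \tfrac73<p_1<p_2<5,\quad a_1a_2\ne0,
\]
with $V$ as in Assumption \ref{ass:eq}, possibly zero. At least one exponent differs from $3$, so our results apply for all signs of $a_1$ and $a_2$. The case $p_1=3$, $p_2=4$, $a_1<0<a_2$ is the equation of quantum droplets \cite{P15}. Here $p=4$, and Assumption \ref{ass:p} is empty. So a radial bound state that satisfies Assumption \ref{ass:nd} is stable under radial perturbations exactly when $\iota=0$, and it is unstable if it changes sign.

\end{document}
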